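\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\D}{\mathrm D}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\interior}{\operatorname{int}}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{question}{Question}

\title[Quasi-conformal VS bi-Lipschitz equivalence]{Quasi-conformal VS bi-Lipschitz equivalence in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the quasi-conformal and Lipschitz categories are equivalent in dimension four.
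Quasi-conformal homeomorphisms between Lipschitz $4$-manifolds can be approximated by locally bi-Lipschitz homeomorphisms, and every quasi-conformal $4$-manifold has an essentially unique compatible Lipschitz structure.
All other dimensions were settled by Sullivan.
The approximation is uniform on manifolds with bounded geometry.
As a consequence, a quasi-conformal map between Riemannian Lie groups is a uniform limit of bi-Lipschitz homeomorphisms, unless both groups are bi-Lipschitz equivalent to Euclidean space.
This answers the Riemannian case of a question of F\"assler, Le Donne, Nicolussi Golo, Ottazzi, and Pansu.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
A quasi-conformal (QC) homeomorphism distorts infinitesimal shapes by a bounded amount, but it may distort sizes without bound.
This paper asks whether the distortion of sizes can be removed by a small perturbation, so that the map becomes bi-Lipschitz (LIP).

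For Lie groups, F\"assler, Le Donne, Nicolussi Golo, Ottazzi, and Pansu \cite{FLNOP} control sizes at large scale: a quasi-conformal map between non-compact geodesic Lie groups is a quasi-isometry, unless the groups are globally Ahlfors regular.
Their Question~1 asks whether such a map lies at bounded distance from a bi-Lipschitz map.
As they observe, the local side of the question runs into an old problem on $4$-manifolds.

For $n\ne4$, Sullivan \cite{Su} proved that every topological $n$-manifold has a Lipschitz structure, and that every homeomorphism between Lipschitz $n$-manifolds can be approximated by locally bi-Lipschitz ones.
Tukia and V\"ais\"al\"a \cite{TV} gave a detailed treatment, with uniform versions for quasi-conformal maps.
In these arguments quasi-conformality serves only to provide compactness, and the approximation itself comes from topology.
In dimension $4$ it cannot come from topology: Donaldson and Sullivan \cite{DS} found topological $4$-manifolds with no quasi-conformal structure, and homeomorphic smooth $4$-manifolds that are not quasi-conformally equivalent.
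This left the question whether QC${}={}$LIP in dimension $4$; see \cite[\S1.6]{FLNOP}, and \cite{Ma} for background.
We know of no earlier solution, and we show that the answer is yes.

\subsection{Main results}
Manifolds are second countable and have no boundary.
A \emph{Lipschitz}, respectively \emph{quasi-conformal}, \emph{structure} is given by an atlas with locally bi-Lipschitz, respectively locally quasi-conformal, transition maps.

\begin{theorem}[see Theorem~\ref{thm:structures}]
Every locally quasi-conformal homeomorphism between Lipschitz $4$-manifolds can be approximated, in the fine $C^0$ topology, by locally bi-Lipschitz homeomorphisms.
Every quasi-conformal $4$-manifold has a compatible Lipschitz structure, which is unique up to locally bi-Lipschitz homeomorphisms close to the identity.
\end{theorem}

In particular, two closed Riemannian $4$-manifolds are quasi-conformally equivalent if and only if they are bi-Lipschitz equivalent.
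On non-compact spaces we have a uniform statement, with bounded geometry understood as in Definition~\ref{def:bg}.

\begin{theorem}[see Theorem~\ref{thm:uniform} and Corollary~\ref{cor:qh}]
Let $f$ be a quasi-conformal homeomorphism between $n$-manifolds with bounded geometry, $n\ge2$.
If $f$ and $f^{-1}$ are uniformly continuous, then $f$ is a uniform limit of bi-Lipschitz homeomorphisms.
This applies to every quasi-conformal map between proper subdomains of $\R^n$, with their quasi-hyperbolic metrics.
\end{theorem}

The new case is $n=4$; for $n\ne4$, the statement on domains is due to Tukia and V\"ais\"al\"a \cite[\S7]{TV}.
Together with the results of \cite{FLNOP}, we obtain the following.

\begin{theorem}[see Theorem~\ref{thm:Lie}]
Let $f:G_1\to G_2$ be a quasi-conformal map between connected Riemannian Lie groups of dimension $n\ge2$.
Then $f$ is a uniform limit of bi-Lipschitz homeomorphisms, or both groups are bi-Lipschitz equivalent to $\R^n$.
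\end{theorem}

So \cite[Question~1]{FLNOP} has a positive answer for Riemannian groups, and their quasi-conformal and bi-Lipschitz classifications coincide.

All three theorems follow from a local statement, Theorem~\ref{thm:local}.
Its proof has two parts, which we now outline.

\subsection{Holes at every scale}
A \emph{hole} of a quasi-conformal map is a ball on which the Jacobian is constant up to a fixed factor.
We first perturb a given map of $\R^4$ so that it has holes at every scale and location; see Theorem~\ref{thm:holes}.

One hole is easy to make: near a point of differentiability, interpolate between the map and an affine map.
This raises the dilatation in a shell around the hole.
The shell needs holes too, and so the losses accumulate.
We stop the accumulation with three tools.

First, we interpolate by an explicit formula, so that in the shell the new map is a composition of boundedly many pieces of the old map, of its inverse, and of smooth maps (Section~\ref{sec:cut}).
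This is a version of the deformation theorems of \v{C}ernavski\u{\i}, Edwards--Kirby, and Sullivan \cite{Ce,EK,Su}.
As in Sullivan's proof, the interpolating map tends to the identity along a Whitney decomposition, but we do not use hyperbolic manifolds.

Second, a long composition can be modified so that, along every trajectory, most of the factors are affine (Section~\ref{sec:short}).
This uses random perturbations and a capacity estimate.
It bounds the number of non-smooth factors, at the price of increasing the dilatation of the smooth ones.

Third, a smooth factor can be made almost conformal along the boundary of a hole, without exceeding a given bound on its distortion outside the hole (Section~\ref{sec:repair}).
Here we use the corrugations of Nash and Kuiper \cite{Na,Ku}, and a failure of rank-one convexity of the kind discovered by Iwaniec for the linear dilatation \cite{Iw}.

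\subsection{Jacobians on porous sets}
After the first part, we have a map $F$ whose Jacobian degenerates only along a porous set.
We then construct quasi-conformal maps $g_1,g_2$ close to the identity such that $g_2\circ F\circ g_1^{-1}$ has Jacobian comparable to $1$; see Theorem~\ref{thm:balance}.

This is a two-sided form of the quasi-conformal Jacobian problem of David and Semmes \cite{DaS}; see \cite{BHS,KMW} for known classes of Jacobians.
The factorization method of \cite{CJR} reduces it to expanding a porous set by prescribed factors.
We can do so at a slow rate that depends on the codimension of the set and on no multiplicative constant.
Therefore finitely many slow expansions suffice.
Some hypothesis such as porosity is needed for this approach, since Bishop \cite{Bi} found a planar $A_1$ weight that is not comparable to any quasi-conformal Jacobian.

\subsection{Open questions}
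Our approximating maps retain the topological complexity of the original map on a porous set.
They give no information on the following well-known problem.

\begin{question}
Are bi-Lipschitz equivalent closed smooth $4$-manifolds diffeomorphic?
\end{question}

Our constructions use the affine structure of $\R^n$, and we do not treat the sub-Riemannian cases of \cite[Question~1]{FLNOP}.

\begin{question}
Does Theorem~\ref{thm:local} hold in all Heisenberg groups?
\end{question}

\section{Spaces and maps}

Let $n\ge2$.
For $X\subset\R^n$, we write $|X|$ for its measure and $X_r$ for its open $r$-neighborhood.
The \emph{density} of $X$ in a ball or cube $B$ is $|X\cap B|/|B|$, and $cB$ is the concentric dilate of $B$.
For a matrix $A$, we write $\|A\|$ for the operator norm and $|A|$ for the Hilbert--Schmidt norm.
The \emph{dilatation} of $A$ is $\|A\|\|A^{-1}\|$.
The smooth function
\[
\Phi(A):=|A|\,|A^{-1}|
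\]
lies between the dilatation and $n$ times the dilatation.

An orientation-preserving embedding $f$ of an open subset of $\R^n$ into $\R^n$ is \emph{$K$-quasi-conformal} if $f\in W^{1,n}_{\rm loc}$ and $\D f$ is almost everywhere invertible with dilatation at most $K$.
Its Jacobian is $J_f$.
Inverses of such maps are $K$-quasi-conformal, and the constants multiply under composition.
We use the following standard facts; see \cite{Va,He}.
In (Q1)--(Q5), all estimates depend only on $n$ and $K$.

\begin{enumerate}[label=(Q\arabic*)]
\item If $f$ is $K$-quasi-conformal on $2B$, then it is quasisymmetric on $B$, with distortion function of power type, and $|f(B)|\asymp(\diam f(B))^n$.
The $K$-quasi-conformal embeddings of $2B$ that fix the center and have $\diam f(B)=1$ form a compact family.
\item Such a map is differentiable almost everywhere and preserves null sets.
There is $\alpha\in(0,1]$ with $|f(X)|\le C(|X|/|B|)^\alpha|f(B)|$ for $X\subset B$.
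If $f$ is defined on $\R^n$, then $J_f$ is an $A_\infty$ weight \cite{Ge73}.
\item An embedding that is $K$-quasi-conformal off a locally finite union of piecewise smooth hypersurfaces is $K$-quasi-conformal.
\item A $K$-quasi-conformal homeomorphism between proper subdomains is uniformly continuous for the quasi-hyperbolic metrics $|dx|/\dist(x,\partial U)$ \cite{GO}.
So the image of a Whitney cube meets boundedly many Whitney cubes, and has size comparable to theirs.
\item Composition with a $K$-quasi-conformal map changes $\int|\nabla u|^n$ by a factor at most $K^{n-1}$.
If a continuous $u\in W^{1,n}(\R^n)$ vanishes outside a ball of radius $r$ and equals $1$ on a continuum of diameter at least $r/2$, then $\int|\nabla u|^n\ge c(n)>0$.
\item If $f$ is quasi-conformal near a closed ball, then its restriction to the ball extends to a quasi-conformal homeomorphism of $\R^n$ \cite{Ge67}.
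\end{enumerate}

We often modify an embedding on a compact set.
If the result is an orientation-preserving local homeomorphism, then by degree theory it is an embedding with the same image.

\begin{definition}
Consider a property of balls that passes to sub-balls.
It holds \emph{densely} in an open set $U$, with constant $\Lambda$, if every ball $B(x,r)\subset U$ contains a ball of radius $r/\Lambda$ with the property.
A compact set $S$ is \emph{porous} if the property of being disjoint from $S$ holds densely in $\R^n$.
\end{definition}

\begin{remark}\label{rem:dense}
If finitely many properties hold densely, then so does their conjunction.
If $f$ is quasi-conformal on $U$ and a property holds densely in $f(U)$, then, by (Q1), the property ``$f(B)$ lies in a ball with the given property'' holds densely in $U$.
Both statements are quantitative.
Also, the property that $2B$ misses a given finite union of compact piecewise smooth hypersurfaces holds densely.
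\end{remark}

\begin{definition}
A smooth embedding $s$ of an open set $V$ is \emph{regular}, with constant $\Lambda$, if $\diam(V)\|\D^2s\|\le\Lambda\|\D s\|$ on $V$.

Fix $K\ge1$.
An embedding of a ball $B$ is an \emph{$(m,\Theta,\Lambda)$-word} if it has the form
\[
s_m\circ f_m\circ s_{m-1}\circ\dots\circ f_1\circ s_0 ,
\]
where each \emph{letter} is an orientation-preserving embedding of the image of $B$ under the preceding letters, the \emph{rough letters} $f_i$ are $K$-quasi-conformal, and the \emph{smooth letters} $s_i$ are regular with constant $\Lambda$ and satisfy $\Phi(\D s_i)\le\Theta$.
\end{definition}

Words restrict to words on sub-balls, and shorter words can be padded with identities.
The \emph{trajectory} of a point is the sequence of its images under the partial compositions.
If a regular map $s:V\to\R^n$ occurs in a composition of quasi-conformal maps on a ball, then $\|\D s\|\asymp\diam s(V)/\diam V$ once the ball is halved.
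By the chain rule, we may therefore invert regular factors and merge consecutive ones, with control on the constants.

\section{Cutting off a map close to the identity}\label{sec:cut}

\begin{lemma}\label{lem:cut}
There are $N_0\ge1$ and $\epsilon_0\in(0,1/(2N_0))$, depending only on $n$, such that the following holds.
Let $E\subset\R^n$ be closed, $V\subset\R^n$ open, $t>0$, and let $g:V\to\R^n$ be an embedding with $|g-\Id|\le\epsilon t$, where $\epsilon\le\epsilon_0$.
Set
\[
V':=\{x:\bar B(x,t)\subset V\},\qquad d(x):=\min\{\dist(x,E),t/2\}.
\]
Then there is an embedding $\tilde g:V'\to\R^n$ such that:
\begin{enumerate}[label=(\roman*)]
\item $|\tilde g(x)-x|\le N_0\epsilon\, d(x)$ for all $x$, and $\tilde g(x)=g(x)$ if $\dist(x,E)\ge t$.
\item For $x\in V'\setminus E$, the restriction of $\tilde g$ to $V'\cap B(x,d(x)/N_0)$ is a composition of at most $N_0$ maps $\beta^{-1}\circ g^{\pm1}\circ\beta$.
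Each $\beta$ is a smooth embedding into $B(x,t/2)$ with $\|\D\beta-\lambda I\|\le\lambda/4$ and $d(x)\|\D^2\beta\|\le N_0\lambda$, where $\lambda:=t/(2d(x))$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first define an interpolation between conjugates of $g$, postponing questions of domains.
Fix an integer $N$ and functions $\chi_1,\dots,\chi_q$ with values in $[0,1]$.
Set $W_0(\beta_0):=\beta_0^{-1}\circ g\circ\beta_0$.
Given $W_{k-1}$, maps $\beta_0,\dots,\beta_k$, and a function $s$, write
\[
W^s:=W_{k-1}\big((1-s)\beta_0+s\beta_k,\dots,(1-s)\beta_{k-1}+s\beta_k\big),
\]
and define
\[
W_k(\beta_0,\dots,\beta_k):=Z_{N-1}\circ\dots\circ Z_0\circ W^0,
\qquad Z_j:=W^{(j+\chi_k)/N}\circ(W^{j/N})^{-1}.
\]
By induction, $W_k(\beta,\dots,\beta)=W_0(\beta)$.
Where $\chi_k=0$, every $Z_j$ is the identity.
Where $\chi_k=1$, the product telescopes to $W^1$.
Thus
\begin{equation}\label{eq:rules}
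W_k(\beta_0,\dots,\beta_k)=
\begin{cases}
W_{k-1}(\beta_0,\dots,\beta_{k-1})&\text{where }\chi_k=0,\\
W_0(\beta_k)&\text{where }\chi_k=1.
\end{cases}
\end{equation}
Here the condition on $\chi_k$ must hold on a ball containing all the intermediate points of the composition.

Cover $\R^n\setminus E$ by balls $B_i=B(x_i,d(x_i)/1000)$, divided into $q=q(n)$ colors so that the balls $20B_i$ of each color are disjoint.
Attach to $B_i$ a standard bump function, equal to $1$ on $2B_i$ and supported in $3B_i$, and the homothety
\[
y\mapsto x_i+\frac{t}{2d(x_i)}(y-x_i).
\]

Fix $x\in V'\setminus E$ and set $r:=d(x)/1000$.
Let $\beta_0$ be the homothety of some $B_i$ containing $x$.
If $x\in5B_i$ for a ball of color $k$, let $\chi_k$ and $\beta_k$ be the data of that ball.
Otherwise, let $\chi_k:=0$ and $\beta_k:=\beta_0$.
On $B(x,r)$ we have $\|\D\beta_k-\lambda I\|\le\lambda/100$ and $|\beta_k-x|\le t/100$.

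The map $W_q(\beta_0,\dots,\beta_q)$ is a composition of $(2N+1)^q$ conjugates of $g^{\pm1}$ by convex combinations $\beta=\sum w_k\beta_k$.
Each $w_k$ is a product of at most $q$ factors $s$ or $1-s$, and so $|\nabla w_k|\le C/(Nr)$.
Since
\[
\D\beta=\sum w_k\D\beta_k+\sum(\beta_k-x)\otimes\nabla w_k
\]
and $t/r=2000\lambda$, a large $N=N(n)$ gives the bounds in (ii) on $B(x,r)$.
By degree theory, $g^{-1}$ is defined on $B(x,t/2)$.
Each conjugate moves points by at most $2\epsilon t/\lambda=4\epsilon d(x)$.
If $\epsilon_0$ is small, then $W_q$ is defined on $B(x,r/2)$, and its intermediate points stay within $r/10$ of the starting point.

By \eqref{eq:rules}, the value of $W_q$ at $y\in B(x,r/2)$ depends only on the balls with $y\in4B_i$.
Indeed, the other colors can be deleted from the list, and $\beta_0$ is irrelevant because some $\chi_k$ equals $1$ on $B(y,r/2)$.
Hence these local definitions agree.
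They define $\tilde g$ on $V'\setminus E$, and we set $\tilde g:=\Id$ on $V'\cap E$.
If $\dist(x,E)\ge t$, then all the $\beta_k$ are the identity.
This proves (i) and (ii), for a suitable $N_0$.

Finally, (i) shows that $\tilde g$ is continuous and sends no point from outside $E$ into $E$.
If $\epsilon_0$ is small, two points outside $E$ with the same image lie in one ball $B(x,r/2)$, where $\tilde g$ is injective.
\end{proof}

\section{Shortening long compositions}\label{sec:short}

\begin{proposition}\label{prop:short}
Let $K_1\ge2$ and $\delta\in(0,1)$.
There are $C=C(n,K_1)$ and $m_0=m_0(n,K_1,\delta)$ such that the following holds.
Let $m\ge m_0$, and let $F_j:U_{j-1}\to U_j$, for $1\le j\le m$, be $K_1$-quasi-conformal homeomorphisms between bounded domains.
Then there is a $C^m$-quasi-conformal homeomorphism $\tilde F:U_0\to U_m$, at bounded quasi-hyperbolic distance from $F_m\circ\dots\circ F_1$, for which the following property holds densely in $U_0$:
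\begin{quote}
$\tilde F$ is a composition of at most $N_0\delta m$ restrictions of the maps $F_j^{\pm1}$ and of at most $Cm$ regular maps with dilatation at most $K_1$.
\end{quote}
The constants of density and regularity depend only on $n,K_1,\delta,m$.
\end{proposition}

\begin{proof}
In this proof, $C$ depends only on $n$ and $K_1$.
Let $d_j$ be the distance to $\partial U_j$.
Decompose each $U_j$ into Whitney cubes $Q$, with side $\ell(Q)$ and with $d_j\ge100\diam Q$ on $Q$.
Let $\tau>0$ be small, to be chosen in Step~4.

\emph{Step 1: each map is made affine on most of its domain.}
There is $\eta_1=\eta_1(n,K_1,\tau)>0$ with the following property.
The interior of each Whitney cube $Q$ of $U_{j-1}$ contains disjoint closed cubes $P$, of side at least $\eta_1\ell(Q)$, that cover all but measure $\tau|Q|$ and admit affine maps $A_P$ of dilatation at most $K_1$ with
\[
|A_P^{-1}\circ F_j-\Id|<\epsilon_0\tau\ell(P)\qquad\text{on }2P.
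\]
For a single map, a finite family of such cubes exists by (Q2) and Vitali's theorem.
The same family serves for all nearby maps, so $\eta_1$ is uniform by (Q1).

Apply Lemma~\ref{lem:cut} to $A_P^{-1}\circ F_j$, with $t=\tau\ell(P)$ and $E=E_P:=(1-4\tau)P$.
We obtain a homeomorphism $\tilde F_j:U_{j-1}\to U_j$ that equals $A_P$ on each $E_P$ and equals $F_j$ outside the cubes $P$.
By (Q3), it is $C$-quasi-conformal with $C$ \emph{independent of $\tau$}.

Let $R_j:=U_{j-1}\setminus\bigcup_P\interior E_P$.
Set $\eta:=c\tau\eta_1$, with $c=c(n)$ small, and
\[
R_j^k:=\{y\in U_{j-1}:\dist(y,R_j)<k\eta\, d_{j-1}(y)\},\qquad k\in\{1,3\}.
\]
Then $R_j^3$ has density at most $C\tau$ in each Whitney cube of $U_{j-1}$.
By (Q2) and (Q4), $\tilde F_j(R_j^3)$ has density at most $C\tau^\alpha$ in each Whitney cube of $U_j$.

\emph{Step 2: random perturbations.}
For each Whitney cube $Q$ of each $U_j$, take a standard bump function $\chi_Q$, equal to $1$ on $2Q$ and supported in $3Q$.
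Take independent random vectors $\xi_Q$, uniformly distributed in the closed unit ball.
For $c'=c'(n)$ small,
\[
p_j:=\Id+c'\sum_{Q\subset U_j}\ell(Q)\chi_Q\xi_Q
\]
is a diffeomorphism of $U_j$ with $\|\D p_j-I\|\le1/4$ and $p_j^{\pm1}(Q)\subset2Q$.
On $2Q$, the vector $\xi_Q$ acts on $p_j$ by a translation.
Conditioning on the other vectors, we see that, for $y\in Q$, both $p_j(y)$ and $p_j^{-1}(y)$ have probability density at most $C/|Q|$.

Set $\Psi_0:=\Id$, $\Psi_j:=p_j\circ\tilde F_j\circ\Psi_{j-1}$, and $\tilde F:=\Psi_m$.
All these maps are $C^m$-quasi-conformal.
Call a trajectory $y_j=\Psi_j(y_0)$ \emph{$k$-bad} if $y_{j-1}\in R_j^k$ for more than $\delta m$ indices $j$.

Fix $i$ and $y_i\in U_i$.
Reveal the trajectory through $y_i$ one step at a time, forwards and backwards.
For each $j\ne i+1$, the conditional probability that $y_{j-1}\in R_j^3$ is at most $C\tau^\alpha$.
For $j>i+1$ this uses the density of $R_j^3$, and for $j\le i$ it uses that of $\tilde F_j(R_j^3)$.
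Hence
\begin{equation}\label{eq:prob}
\mathbb P(\text{the trajectory through $y_i$ is $3$-bad})\le2^m(C\tau^\alpha)^{\delta m-1}.
\end{equation}

\emph{Step 3: one bad trajectory forces many.}
Suppose that $(y_j)$ is $1$-bad.
On $U_0$, define
\[
\varrho:=\max_{0\le j\le m}\frac{|\Psi_j-y_j|}{\eta\, d_j(y_j)},\qquad
W:=\{\varrho<1\},\qquad u:=\min\{1,(2-2\varrho)_+\}.
\]
All trajectories starting in $W$ are $3$-bad.
Follow a ray from $y_0$ until $\varrho$ first equals $1/2$.
For some $j$, the image of this segment under $\Psi_j$ has diameter at least $\eta d_j(y_j)/2$, while $u\circ\Psi_j^{-1}$ vanishes outside $B(y_j,\eta d_j(y_j))$.
By (Q5),
\[
C^{-m}\le\int|\nabla u|^n
\le\sum_{i=0}^m\frac{2^n}{(\eta d_i(y_i))^n}\int_W\|\D\Psi_i\|^n
\le C^m\sum_{i=0}^m\frac{|\Psi_i(W)|}{(\eta d_i(y_i))^n}.
\]
So there is $C_1=C_1(n,K_1)$ such that, for some $i$ and a Whitney cube $Q\ni y_i$ of $U_i$, the following event $\mathcal E_Q$ occurs:
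the points of $2Q$ with $3$-bad trajectory have measure at least $C_1^{-m}\eta^n|Q|$.

\emph{Step 4: choice of the perturbations.}
By \eqref{eq:prob} and Markov's inequality,
\[
\mathbb P(\mathcal E_Q)\le C^m\eta^{-n}(C\tau^\alpha)^{\delta m-1}.
\]
By (Q4), one step of a trajectory, in either direction and for any value of the random vectors, leads from a given Whitney cube to one of at most $C$ cubes.
Thus each event depends on at most $C^m$ vectors, and each vector affects at most $C^m$ events.
The Lov\'asz Local Lemma \cite[Chapter~5]{AS} says that finitely many events can be avoided simultaneously if each has probability at most $p$, each is mutually independent of all but $k$ others, and $ep(k+1)\le1$.
It therefore applies to every finite family of our events, provided that
\[
C^m\eta^{-n}(C\tau^\alpha)^{\delta m-1}\le1 .
\]
Choose first $\tau$ with $C(C\tau^\alpha)^\delta\le1/2$.
This fixes $\eta$, and the inequality then holds for all $m\ge m_0$.

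The possible trajectories from a compact set $X\subset U_0$ meet only finitely many cubes.
By Step~3, we can choose the vectors so that no trajectory from $X$ is $1$-bad.
This is a closed condition on the vectors, because the sets $R_j^1$ are open.
By Tychonoff's theorem, some choice has no $1$-bad trajectory at all.

\emph{Step 5: conclusion.}
The bound on the quasi-hyperbolic distance follows from (Q4).
By Remark~\ref{rem:dense}, the following holds for a dense family of balls $B$.
For each $j$, the map $p_j$ is regular on the relevant image of $B$, and on $\Psi_{j-1}(B)$ the map $\tilde F_j$ is affine, or equals $F_j$, or is given by one formula from Lemma~\ref{lem:cut}(ii).
The last two cases are needed only when $\Psi_{j-1}(B)\subset R_j$, and so for at most $\delta m$ indices.
Each such index contributes at most $N_0$ restrictions of $F_j^{\pm1}$.
\end{proof}

\section{Restoring conformality along a hypersurface}\label{sec:repair}

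In this section and in the next one, $n=4$.
Thus $\Phi\ge4$, with equality for conformal matrices.

\begin{proposition}\label{prop:repair}
There is $\Theta_0\ge6$ such that the following holds for all $\Theta\ge\Theta_0$.
Let $A$ be a matrix with $\det A>0$ and $\Phi(A)\le\Theta$, and let $H\subset\R^4$ be a compact domain with smooth boundary.
Then there are a bi-Lipschitz homeomorphism $a$ of $\R^4$ and a bounded open set $O\supset H$ with piecewise smooth boundary such that:
\begin{enumerate}[label=(\roman*)]
\item $a=A$ outside $O$, the map $a$ is smooth in $O$, and $\dist(\cdot,\partial O)\|\D^2a\|$ is bounded there;
\item $\sup_{O\setminus\interior H}\Phi(\D a)<\Theta$;
\item $\Phi(\D a)<5$ on $\partial H$.
\end{enumerate}
\end{proposition}

It is essential that (ii) holds even when $\Phi(A)=\Theta$.
We call $a$ \emph{admissible} if it is a bi-Lipschitz homeomorphism satisfying (i) and (ii) for some $O$.
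Near $\Sigma:=\partial H$, let $d$ be the signed distance to $\Sigma$, positive outside $H$.
Let $\nu:=\nabla d$, and let $\pi$ be the nearest-point projection to $\Sigma$.

\subsection{Existence of an admissible map}
Let $T$ be the gradient of $\log\Phi$ at $A$, regarded as a matrix.

\begin{lemma}\label{lem:loop}
If $\Theta=\Phi(A)$ is large enough and $T$ is singular, then there are a vector $\xi\ne0$ and arbitrarily small smooth periodic maps $b:\R\to\R^4$, with mean zero, such that $\Phi(A+b(s)\otimes\xi)<\Theta$ for all $s$.
\end{lemma}

\begin{proof}
After rotations and scaling, $A$ is diagonal with entries $\sigma_1\ge\dots\ge\sigma_4>0$, and $|A|^2=|A^{-1}|^2=\Theta$.
Then $T$ is diagonal with entries $c_i/\sigma_i$, where $c_i:=(\sigma_i^2-\sigma_i^{-2})/\Theta$.
Below, $o(1)$ refers to $\Theta\to\infty$.

The numbers $u:=\Theta/\sigma_1^2$ and $u':=\Theta\sigma_4^2$ lie in $[1,4]$.
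Since $T$ is singular, we have $\sigma_k=1$ for some $k\in\{2,3\}$.
Let $j$ be the other index in $\{2,3\}$.
Then
\[
u+u'=2+\sigma_j^2/\sigma_1^2+\sigma_4^2/\sigma_j^2+o(1)\le3+o(1),
\]
because the two ratios are at most $1$ and their product tends to $0$.

Set $x:=1/c_1=u+o(1)$ and $y:=-1/c_4=u'+o(1)$.
For a small fixed $\vartheta>0$, define
\[
\xi:=e_1+\vartheta e_k+\vartheta^2e_4,\qquad
v:=xe_1-\frac{x+y}{\vartheta}e_k+\frac{y}{\vartheta^2}e_4 .
\]
Since $v\cdot\xi=0$, the inverse of $A_t:=A(I+tv\otimes\xi)$ is $(I-tv\otimes\xi)A^{-1}$.
Since $\sum c_iv_i\xi_i=0$, the sums $\sum\sigma_i^{2}v_i\xi_i/\Theta$ and $\sum\sigma_i^{-2}v_i\xi_i/\Theta$ have a common value $z=1+o(1)$.
Expanding,
\begin{align*}
|A_t|^2/\Theta&=1+2zt+(u+O(\vartheta^2)+o(1))t^2,\\
|A_t^{-1}|^2/\Theta&=1-2zt+(u'+O(\vartheta^2)+o(1))t^2 .
\end{align*}
Taking first $\vartheta$ small and then $\Theta$ large, we get $\Phi(A_t)^2/\Theta^2=1-\kappa t^2+O(t^3)$ with $\kappa\ge1/2$.

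As $T\xi\ne0$, there is a vector $v'$ such that the derivative of $\Phi^2/\Theta^2$ at $A$ in the direction $v'\otimes\xi$ is $\kappa/2$.
For $b(s):=t\cos(s)Av+t^2\cos(2s)v'$, we obtain
\[
\frac{\Phi(A+b(s)\otimes\xi)^2}{\Theta^2}
=1-\kappa t^2\cos^2s+\frac\kappa2t^2\cos2s+O(t^3)=1-\frac\kappa2t^2+O(t^3).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:admissible}
If $\Theta$ is large enough, then an admissible map exists for all $A$ and $H$ as in Proposition~\ref{prop:repair}.
\end{lemma}

\begin{proof}
If $\Phi(A)<\Theta$, take $a=A$.
Assume $\Phi(A)=\Theta$.
In both cases below, $a-A$ has arbitrarily small Lipschitz constant, and so $a$ is a bi-Lipschitz homeomorphism.

\emph{Case 1: $T$ is invertible.}
Let $\zeta$ be a $1$-Lipschitz function supported in $[-3\delta,\delta]$, smooth on $(-\infty,\delta)$, with $\zeta(s)=\delta-s$ on $[0,\delta]$.
Set $a:=A+t\zeta(d)T\nu$, and let $O$ be the $\delta$-neighborhood of $H$.
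Where $0\le d<\delta$,
\[
\log\Phi(\D a)=\log\Theta-t|T\nu|^2+O(t\delta+t^2).
\]
So $a$ is admissible for small $\delta,t>0$.

\emph{Case 2: $T$ is singular.}
Take $\xi$ and $b$ from Lemma~\ref{lem:loop}.
Normalize $\xi$, and choose orthonormal coordinates $(x',x_4)$ with $\xi=e_4$.
Let $\Gamma$ be a periodic primitive of $b$.
Define
\[
d_\pm:=\delta(R-|x'|^2/R)\pm x_4,\qquad O:=\{d_+>0,\ d_->0\}.
\]
Given $\delta>0$, the lens $O$ contains $H$ when $R$ is large.
On $O$, the functions $w:=d_+d_-/(d_++d_-)$ and $\psi:=\log(d_+/d_-)$ satisfy $|w\nabla\psi-\xi|\le2\delta$ and $|\nabla w|\le1+2\delta$.
Moreover, $w$ tends to $0$ at $\partial O$, and $w\ge\frac12\dist(\cdot,\partial O)$.
Set $a:=A+\omega^{-1}w\,\Gamma(\omega\psi)$ in $O$, and $a:=A$ elsewhere.
Then
\[
\D a=A+b(\omega\psi)\otimes\xi+O(\delta+1/\omega)\qquad\text{in }O,
\]
and $w\|\D^2a\|$ is bounded.
So $a$ is admissible for $\delta$ small and $\omega$ large.
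\end{proof}

\subsection{Corrugations}

\begin{proof}[Proof of Proposition~\ref{prop:repair}]
Start from an admissible map $a$.
We modify it finitely many times, in thinner and thinner neighborhoods of $\Sigma$.

A \emph{normal move} replaces $a$ by $a+\delta\zeta_1(d/\delta)\,b\circ\pi$.
Here $b:\Sigma\to\R^4$ is smooth, and $\zeta_1\in C_c^\infty(-1,1)$ satisfies $\zeta_1(0)=0$, $\zeta_1'(0)=1$, and $|\zeta_1'|\le1$.
The move fixes $a|_\Sigma$ and adds $b$ to the normal derivative.
In the modified layer, the new differential is within $\max|b|+O(\delta)$ of the old values of $\D a$ on $\Sigma$.
Hence, by finitely many small normal moves, we can change the normal derivative along any path on which $\det>0$ and $\Phi<\Theta$, and the map remains admissible.

Let $\gamma$ be the metric induced by $a$ on $\Sigma$, and take traces with respect to the Euclidean metric $\gamma_E$ of $\Sigma$.
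In orthonormal frames adapted to $\Sigma$ and $a(\Sigma)$,
\[
\D a=\begin{pmatrix}B&v\\0&h\end{pmatrix},\qquad
\Phi(\D a)^2=\big(\operatorname{tr}\gamma+|v|^2+h^2\big)\Big(\operatorname{tr}\gamma^{-1}+\frac{1+|B^{-1}v|^2}{h^2}\Big).
\]
Shrink $v$ to $0$, and then move $h$ to $(\operatorname{tr}\gamma/\operatorname{tr}\gamma^{-1})^{1/4}$.
Along this path, $\Phi$ does not increase.
Call the resulting normal derivative \emph{optimal}.
For this choice,
\[
\Phi(\D a)=\Psi(\gamma):=1+\sqrt{\operatorname{tr}\gamma\,\operatorname{tr}\gamma^{-1}}\qquad\text{on }\Sigma .
\]
So we may assume that the normal derivative is optimal, and then $\max\Psi(\gamma)<\Theta$.

Choose a constant $\lambda$ with $\lambda\gamma_E>\gamma$, and set $\gamma_t:=(1-t)\gamma+t\lambda\gamma_E$.
The ratios of the eigenvalues of $\gamma_t$ move monotonically to $1$.
Therefore $\Psi(\gamma_t)\le\Psi(\gamma)$ and $\Psi(\gamma_1)=4$.
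As in \cite{Na}, write $\lambda\gamma_E-\gamma=\sum_{i=1}^I\rho_i^2\,d\phi_i^2$, with $\rho_i$ and $\phi_i$ smooth on $\Sigma$.

Fix a large integer $N$, and let $\rho:=\rho_i/\sqrt N$ and $\phi:=\phi_i$ for some $i$.
For the current map $a$, let $\mathbf n$ be the unit normal of $a(\Sigma)$, and let $\mathbf t$ be the tangent field determined by $\mathbf t\cdot da=d\phi$.
Define on $\Sigma$
\[
V:=\frac1\omega\Big(\sqrt2\,\rho\sin(\omega\phi)\,\mathbf n-\frac{\rho^2}4\sin(2\omega\phi)\,\mathbf t\Big).
\]
Since $2\cos^2s-\cos2s=1$, adding $V$ to $a|_\Sigma$ adds $\rho^2d\phi^2+O(N^{-2})+O(1/\omega)$ to the induced metric.
Replace $a$ by $a+\zeta_0(d/\delta)V\circ\pi$, where $\zeta_0\in C_c^\infty(-1,1)$ equals $1$ near $0$.
Take first $\delta$ small and then $\omega$ large.
In the modified layer, the new differential is then within $O(N^{-1/2})$ of the old values on $\Sigma$.
One normal move of size $O(N^{-1/2})$ makes the normal derivative optimal again.

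Run through the indices $i=1,\dots,I$ a total of $N$ times.
The induced metric always stays within $O(1/N)$ of some $\gamma_t$, and ends within $O(1/N)$ of $\gamma_1$.
Every differential created in the process is within $O(N^{-1/2})$ of an optimal one for such a metric.
The implicit constants do not depend on $N$, because higher derivatives of $a$ affect only the choices of $\delta$ and $\omega$.
So, for large $N$, all the maps are admissible and the last one satisfies (iii).
\end{proof}

\section{Holes at every scale}

Fix $K\ge1$.
Given $m,\Theta,\Lambda$, we say that a ball is a \emph{hole} for $F$ if $\operatorname{ess\,sup}J_F\le\Lambda\operatorname{ess\,inf}J_F$ on it.
A ball is \emph{good} if it is a hole, or if $F$ is an $(m,\Theta,\Lambda)$-word on it.

\subsection{Making one hole}
In the next statement, the same constants appear in the hypothesis and in the conclusion.

\begin{proposition}\label{prop:surgery}
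There are $m$, $\Theta\ge4$, $\Lambda\ge K$, and $\theta\in(0,1)$, depending only on $K$, such that the following holds.
Let $F$ be an $(m,\Theta,\Lambda)$-word on a ball $B\subset\R^4$ of radius $r$.
Then there are a ball $P\subset B$ of radius $r'\ge\theta r$ and a $\Lambda$-quasi-conformal embedding $\tilde F$ of $P$, equal to $F$ outside $\frac12P$, such that $P$ contains a hole for $\tilde F$ of radius $r'/\Lambda$, and good balls for $\tilde F$ are dense in $P$ with constant $\Lambda$.
\end{proposition}

\begin{proof}
Let $m$ be the number $m_0$ of Proposition~\ref{prop:short} for $K_1:=6K$ and $\delta:=1/(2N_0^2)$.
We will choose $\Theta\ge\Theta_0$ in Step~3, in terms of $K$ and $m$ only.

A \emph{model} is a tuple $(A_0,L_1,A_1,\dots,L_m,A_m)$ of matrices of determinant $1$, where $\Phi(A_i)\le\Theta$ and the $L_i$ have dilatation at most $K$.
A word is \emph{$\epsilon$-close} to the model if all its letters are defined on $B(0,1/\epsilon)$, and on that ball $\|f_i-L_i\|_{C^0}<\epsilon$ and $\|s_i-A_i\|_{C^2}<\epsilon$.
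In Steps 1--3 we fix a model.
We treat every word $F$ that is $\epsilon$-close to it and has $\Phi(\D s_i)\le\Theta$, with $\epsilon$ small depending on the model.

\emph{Step 1: the smooth letters.}
Let $H_0$ be the closed unit ball.
Inductively, let $a_i$ and $O_i$ be given by Proposition~\ref{prop:repair} for $A_i$ and $H_i$, and set $H_{i+1}:=L_{i+1}a_i(H_i)$.
Define
\begin{gather*}
G:=a_m\circ L_m\circ\dots\circ L_1\circ a_0,\\
s_i':=s_i+a_i-A_i,\qquad F':=s_m'\circ f_m\circ\dots\circ f_1\circ s_0' .
\end{gather*}
Take $P=B(0,R)$, with $R>10$ so large that $G$-trajectories starting outside $\frac13P$ stay at distance at least $1$ from the sets $O_i$.
As $\epsilon\to0$, the $F'$-trajectories from $P$ converge uniformly to the $G$-trajectories.
So, for small $\epsilon$, the maps $s_i'$ are bi-Lipschitz, and $F'$ is an embedding of $P$ that equals $F$ outside $\frac12P$.

Moreover,
\begin{equation}\label{eq:outside}
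\Phi(\D s_i')\le\Theta\quad\text{along the $F'$-trajectories from $P\setminus H_0$, off the sets $\partial O_i$}.
\end{equation}
Indeed, $s_i'=s_i$ outside $O_i$.
Inside $O_i$, such a trajectory is close to the complement of $H_i$, and we use the strict inequality in Proposition~\ref{prop:repair}(ii).

Let $\Sigma:=\partial H_0$.
Choose $t\in(0,1/10)$ such that the $G$-trajectories from $\Sigma_{5t}$ pass through points of $O_i$ where $\Phi(\D a_i)<5$.
On $\Sigma_{5t}$, the map $G$ is smooth with dilatation at most $(5K)^{m+1}$.
For small $\epsilon$, we have $\Phi(\D s_i')\le6$ along the $F'$-trajectories from $\Sigma_{4t}$.
So, on $\Sigma_{4t}$, the map $F'$ is a composition of the $m+1$ maps $s_0'$ and $s_i'\circ f_i$, which are $K_1$-quasi-conformal.

\emph{Step 2: shortening and cutting.}
Take a fine cubical grid, so that the cubes meeting the closure of $\Sigma_{3t}$ lie in $\Sigma_{4t}$.
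Apply Proposition~\ref{prop:short} in the interior of each of these cubes.
This changes neither the image of the cube nor the boundary values.
By (Q3), we get a quasi-conformal embedding $F''$ of $P$.

If the mesh and $\epsilon$ are small, then $g:=G^{-1}\circ F''$ satisfies $|g-\Id|\le\epsilon_0t$ on $V:=\Sigma_{3t}$.
Apply Lemma~\ref{lem:cut} with $E=H_0$, and define
\[
\tilde F:=G\ \text{ on }H_0,\qquad
\tilde F:=G\circ\tilde g\ \text{ on }\Sigma_{2t},\qquad
\tilde F:=F''\ \text{ elsewhere}.
\]
This is an embedding, equal to $F$ outside $\frac12P$.
Its dilatation, and the oscillation of $\log J_{\tilde F}$ on $H_0$, are bounded in terms of the model.

\emph{Step 3: good balls are dense.}
By Remark~\ref{rem:dense}, the balls of the following four kinds are dense in $P$.
The constants of density and regularity depend only on the model.
\begin{enumerate}[label=(\alph*)]
\item Balls in $H_0$. These are holes.
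\item Balls outside $H_0$ and outside the cubes, whose successive images stay away from the sets $\partial O_i$, relative to their size.
There $\tilde F=F'$ is a word with $m$ rough letters, and its smooth letters have $\Phi\le\Theta$ by \eqref{eq:outside}.
\item Balls on which $\tilde F=F''$ has the form given by Proposition~\ref{prop:short}.
\item Balls on which $\tilde F=G\circ\tilde g$ is given by one formula from Lemma~\ref{lem:cut}(ii), and each occurrence of $(F'')^{\pm1}$ in that formula has the form given by Proposition~\ref{prop:short}.
\end{enumerate}
In (c) and (d), there are at most $N_0^2\delta(m+1)\le m$ restrictions of the maps $f_i^{\pm1}$.
The other factors are regular.
At most $N_0+1$ of them are restrictions of $G^{\pm1}$ with dilatation at most $(5K)^{m+1}$.
The remaining ones number at most $C(K)m$ and have dilatation at most $K_1$.
After merging consecutive smooth factors, we get a word whose smooth letters satisfy $\Phi\le C(K)^m$, for a larger $C(K)$.
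This bound depends neither on the model nor on $\Theta$.
We choose $\Theta:=\max\{\Theta_0,C(K)^m\}$.

\emph{Step 4: uniform constants.}
The set of models is compact, so finitely many of the above constructions suffice.
We obtain $\epsilon_*>0$ and $\Lambda\ge K$ such that the conclusion holds, with constant $\Lambda$ and on a ball $B(0,R)$ with $R>10$, for every word that is $\epsilon_*$-close to some model.

It remains to show that every $(m,\Theta,\Lambda)$-word on the unit ball becomes $\epsilon_*$-close to a model after translating and rescaling its source, target, and intermediate spaces, with bounded magnification of the source.
Otherwise, take a sequence of words for which no bounded magnification suffices.
Normalize the spaces so that all partial compositions fix $0$ and map $B(0,1/2)$ to sets of diameter $1$.
By (Q1), along a subsequence the letters converge locally uniformly to quasi-conformal embeddings.
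The smooth letters have locally uniformly bounded second derivatives, and so they converge in $C^1$.

By (Q2), there is a trajectory along which all limit letters are differentiable, with differentials that form a model up to scalar factors.
Under blow-up along this trajectory, the limit letters converge to that model, and the bounds on the second derivatives tend to $0$.
So one fixed magnification makes all late terms of the subsequence $\epsilon_*$-close to the model.
This is a contradiction.
\end{proof}

\subsection{Iteration}

\begin{theorem}\label{thm:holes}
Let $f$ be a $K$-quasi-conformal homeomorphism of $\R^4$, and let $\epsilon>0$.
There are a $\Lambda$-quasi-conformal homeomorphism $F$ with $|F-f|\le\epsilon$, and a family of holes for $F$, with disjoint closures and radii less than $1/10$, such that the set $S$ of points of $\bar B(0,2)$ lying in none of these holes is porous.
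\end{theorem}

\begin{proof}
Take $r_0<1/10$ and set $r_{k+1}:=\theta r_k/(4\Lambda^2)$.
We construct $\Lambda$-quasi-conformal homeomorphisms $F_k$ such that
\begin{equation}\label{eq:invariant}
\text{every ball of radius $r\le r_k$ contains a good ball for $F_k$ of radius $r/\Lambda$,}
\end{equation}
and we mark some holes along the way.
The map $F_0:=f$ is a word on every ball.

Given $F_k$, take a maximal family of disjoint closed balls of radius $r_k$ centered in $\bar B(0,2)$.
Discard those that meet the closure of a hole marked earlier.
In each remaining ball, take a good ball of radius $r_k/\Lambda$.
If it is a hole, mark it.
Otherwise, modify $F_k$ by Proposition~\ref{prop:surgery} and mark the new hole.
This defines $F_{k+1}$.

A ball of radius at most $r_{k+1}$ either lies in one of the balls $P$ just used, or misses all the balls $\frac12P$.
So \eqref{eq:invariant} holds for $k+1$, by Proposition~\ref{prop:surgery} in the first case and by induction in the second.

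The maps $F_k$ agree with $f$ outside $B(0,3)$, so they are uniformly H\"older on that ball.
Each modification preserves the image of a ball of radius $r_k$.
Hence $|F_{k+1}-F_k|\le Cr_k^{c}$, with $C,c>0$ independent of $r_0$.
For small $r_0$, the maps converge to a $\Lambda$-quasi-conformal homeomorphism $F$ within $\epsilon$ of $f$.
Marked holes are never modified again.

Let $x\in S$ and $k\ge0$.
By maximality, $\bar B(x,3r_k)$ meets the closure of a marked hole of radius at least $r_{k+1}$.
So $B(x,5r_k)$ contains a ball of radius $r_{k+1}$ disjoint from $S$.
Since $r_{k+1}/r_k$ is constant, $S$ is porous.
\end{proof}

\section{Jacobians on porous sets}

In this section, $n\ge2$ is arbitrary.

\subsection{Expanding a sparse set}
The \emph{size} of a diffeomorphism $\phi$ of $\R^n$ is the supremum of $|\phi-\Id|$, $\|\D\phi\|$, $\|\D\phi^{-1}\|$, and $\|\D^2\phi\|$.
We first increase the volume of a sparse set by moving points almost only in one prescribed direction.

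\begin{lemma}\label{lem:direction}
There is $c_0=c_0(n)\in(0,1)$ such that the following holds for all large $\Pi$.
Let $\delta\in[1/\Pi,c_0]$, and suppose that $X_{1/\Pi}$ has density at most $\delta$ in every ball of radius $\Pi$.
Let $e$ be a unit vector and $B$ a ball of radius $L\in[\Pi^{11},\exp\Pi]$.
Let $\rho:\R^n\to[1,c_0/\delta]$ be smooth, equal to $1$ outside $2B$, with first and second derivatives bounded by $1$.
Then there is a diffeomorphism $\phi$ of size at most $\Pi^{11}$, equal to the identity outside $4B$, such that:
\begin{enumerate}[label=(\roman*)]
\item $J_\phi\le2\rho$ everywhere, and $J_\phi\ge\rho/4$ on $X$;
\item $\|A(\D\phi-I)\|\le\Pi^{11}|Ae|+\|A\|/\Pi$ for every matrix $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use coordinates $(x',x_n)$ with $e=e_n$.
We first shear the space, so that \emph{every} line parallel to $e$ spends little time near $X$.
Let $b$ be a bump function, equal to $1$ on $[0,1]$ and supported in $(-1,2)$.
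Let $\xi_j$, $j\in\mathbb Z$, be independent and uniformly distributed in the unit ball of $\R^{n-1}$.
Set
\[
\gamma(s):=\Pi\sum_jb(s/\Pi^3-j)\xi_j,\qquad \omega(x):=x+\chi(x)(\gamma(x_n),0),
\]
where $\chi$ is a standard bump function, equal to $1$ on $3B$ and supported in $4B$.
Then $\|\D\omega-I\|\le C\Pi^{-2}\le1/\Pi$.

For $y'\in\R^{n-1}$, let $Y_j(y')$ be the proportion of those $s\in[j\Pi^3,(j+1)\Pi^3]$ for which $(y'-\gamma(s),s)\in X_{1/\Pi}$.
We have $|\gamma(s)|\le3\Pi$, and $\gamma(s)$ has probability density at most $C\Pi^{1-n}$.
So $\mathbb EY_j\le C\delta$.
The variables $Y_j$ in a residue class modulo $3$ are independent.
By Hoeffding's inequality, the mean of $3\Pi^4$ consecutive $Y_j$ exceeds $(C+1)\delta$ with probability at most $3\exp(-2\Pi^2)$.

Let $y'$ range over a $(2\Pi)^{-1}$-net.
At most $(CL\Pi)^n\le\exp(2n\Pi)$ of these means concern the ball $2B$.
So some choice of $\gamma$ makes all of them at most $(C+1)\delta$.
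For this choice, every segment parallel to $e$ of length $\ell:=3\Pi^7$ meets $\omega(X_{1/(2\Pi)}\cap2B)$ in length at most $C\delta\ell$.

Take $\zeta:\R^n\to[0,1]$, equal to $1$ on $X$ and supported in $X_{1/(2\Pi)}$, with $k$-th derivatives $O(\Pi^k)$.
Define
\[
v:=((\rho-1)\zeta)\circ\omega^{-1},\qquad u(x):=\int_0^\ell(1-s/\ell)\,v(x-se)\,ds .
\]
Then $\partial_nu=v-\bar v$, where $\bar v(x)$ is the mean of $v$ on the segment $[x-\ell e,x]$.
We have $0\le\bar v\le Cc_0\le1/2$ if $c_0$ is small.
So $\psi:=\Id+ue$ is a diffeomorphism with Jacobian $1+v-\bar v$, equal to the identity outside $3B$.

Set $\phi:=\psi\circ\omega$.
Then (i) holds.
The function $u$ and its first two derivatives are $O(\Pi^{10})$, which bounds the size.
Finally, (ii) follows from $\D\phi-I=(e\otimes\nabla u)\D\omega+(\D\omega-I)$.
\end{proof}

Next, we let the direction vary from place to place.

\begin{lemma}\label{lem:round}
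There are $p,q,C$, depending only on $n$, such that the following holds for $\epsilon\in(0,1)$ and all $M\ge M(n,\epsilon)$.
Let $S$ be compact, and suppose that $S_2$ has density at most $M^{-\epsilon/2}$ in every ball of radius $M$.
Set $L:=M^p$, let $\{x_i\}$ be a maximal $L/2$-separated subset of $S$, and let $B_i:=B(x_i,L)$.
Given unit vectors $e_i$ and numbers $\rho_i\in[1,M^{\epsilon/(4q)}]$, there is a diffeomorphism $\phi$ of size at most $L$, equal to the identity outside $S_{4L}$, with the following properties.
For $x\in S_1$ and $I(x):=\{i:x\in5B_i\}$,
\begin{enumerate}[label=(\roman*)]
\item $C^{-1}\min_{I(x)}\rho_i\le J_\phi(x)\le C\max_{I(x)}\rho_i$;
\item if $|Ae_i|\le\|A\|/L$ for all $i\in I(x)$, then $\|A\,\D\phi(x)\|\le2\|A\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Divide the balls into $q=q(n)$ colors, so that the balls $4B_i$ of each color are disjoint.
Take functions $\chi_i$ with values in $[0,1]$, supported in $2B_i$, with $k$-th derivatives $O(L^{-k})$ and with sum $1$ on $S_1$.
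Set $\Pi_1:=M$, $\Pi_{j+1}:=\Pi_j^{13}$, and $p:=13^{q+1}$, so that $L=\Pi_{q+2}$.

We construct $\phi^{(j)}=\phi_j\circ\dots\circ\phi_1$, of size at most $\Pi_{j+1}/(2q)$, starting from $\phi^{(0)}=\Id$.
The map $\phi_j$ is obtained by applying Lemma~\ref{lem:direction} in each ball $B_i$ of color $j$, with
\[
\Pi=\Pi_j,\quad X=\phi^{(j-1)}(S_1),\quad e=e_i,\quad\rho=\rho_i^{\chi_i},\quad\delta=c_0M^{-\epsilon/(4q)} .
\]
To check the hypothesis, note that $X_{1/\Pi_j}\subset\phi^{(j-1)}(S_2)$.
The map $\phi^{(j-1)}$ moves points by less than $\Pi_j$ and has Jacobian at most $(2M^{\epsilon/(4q)})^{j-1}$.
So the relevant density is at most $CM^{(j-1)\epsilon/(4q)-\epsilon/2}\le\delta$.
The bound on the size of $\phi^{(j)}$ follows from the chain rule.

Set $\phi:=\phi^{(q)}$.
The points $\phi^{(j)}(x)$ lie within $\Pi_{q+1}$ of $x$, and over this distance each $\rho_i^{\chi_i}$ varies by a factor at most $2$.
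Hence $J_\phi(x)\asymp\prod_i\rho_i^{\chi_i(x)}$, which gives (i).
For (ii), we telescope:
\[
\|A(\D\phi-I)\|\le\sum_{j=1}^q\|A(\D\phi_j-I)\|\,\|\D\phi^{(j-1)}\|
\le\|A\|\sum_{j=1}^q\Big(\frac{\Pi_j^{11}}L+\frac1{\Pi_j}\Big)\frac{\Pi_j}{2q}\le\|A\|.\qedhere
\]
\end{proof}

\subsection{Slow expansion}
For a non-empty compact set $S$, let $\mathcal B(S)$ be the family of balls centered in $S$ with radius at most $1$.
For $z\in\R^n$, let $z^*$ be a nearest point of $S$.
For $z\notin S$, set
\[
B_z:=B(z^*,\min\{1,\dist(z,S)\}).
\]
In the next statement, it is crucial that $\kappa$ does not depend on $C_0$.

\begin{proposition}\label{prop:slow}
For every $\epsilon\in(0,1)$ there is $\kappa=\kappa(n,\epsilon)>0$ such that the following holds.
Let $S$ be compact and $\lambda:\mathcal B(S)\to(0,\infty)$.
Suppose that there are $C_0,a>0$ such that
\begin{equation}\label{eq:slow}
|S_r\cap B|\le C_0\Big(\frac rR\Big)^{\epsilon}|B|,\qquad
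\frac1{C_0}\Big(\frac Rr\Big)^a\le\frac{\lambda(B')}{\lambda(B)}\le C_0\Big(\frac Rr\Big)^\kappa,
\end{equation}
whenever $B,B'\in\mathcal B(S)$ intersect and have radii $R\ge r$.
Then there are quasi-conformal homeomorphisms $g$ of $\R^n$, arbitrarily uniformly close to the identity, with $J_g(z)\asymp\lambda(B_z)^n$ for $z\notin S$.
The constants in this comparison may depend on $g$.
\end{proposition}

\begin{proof}
Let $p,q$ be as in Lemma~\ref{lem:round}.
Set $s:=4n+5$ and $\kappa:=\epsilon/(8qnps)$.
Take $M$ large, depending on $n,\epsilon,C_0,a$, and set $L:=M^p$.
For small $r_0$, define
\[
r_k:=L^{-sk}r_0,\qquad
\mu_k(z):=\Big(\frac{\lambda(B(z^*,Lr_k))}{\lambda(B(z^*,Lr_0))}\Big)^n .
\]
We construct diffeomorphisms $g_k$, starting from $g_0=\Id$, such that on $S_{r_k}$
\begin{equation}\label{eq:induction}
C_1^{-1}\le\frac{J_{g_k}}{\mu_k}\le C_1,\qquad
\|\D g_k\|^n\le L^{4n}J_{g_k},\qquad
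r_k\|\D^2g_k\|\le L^3\|\D g_k\| ,
\end{equation}
where $C_1$ depends only on $n$ and $C_0$.

Given $g_k$, we apply Lemma~\ref{lem:round} with $r_{k+1}$ as the unit of length.
Its density hypothesis follows from \eqref{eq:slow}.
Let $e_i$ be a direction of least stretch of $\D g_k(x_i)$, and let $\rho_i:=\mu_{k+1}(x_i)/J_{g_k}(x_i)$.
With constants independent of $M$,
\[
cL^{san}\le\rho_i\le CL^{s\kappa n}=CM^{\epsilon/(8q)} .
\]
So the lemma applies and gives a map $\phi_{k+1}$.
We set $g_{k+1}:=g_k\circ\phi_{k+1}$.

By \eqref{eq:induction}, on $6B_i$ the oscillation of $\D g_k$ is at most $CL^{4-s}\|\D g_k\|$, while the least singular value is at least $L^{-4n}\|\D g_k\|$.
Hence $\|\D g_k\|$, $J_{g_k}$, and $|\D g_k\,e_i|$ vary by a factor at most $2$ on $6B_i$.

Let $z\in S_{r_{k+1}}$ and $A:=\D g_k(\phi_{k+1}(z))$.
For $i\in I(z)$, we have $\rho_i\det A\asymp\mu_{k+1}(x_i)\asymp\mu_{k+1}(z)$, with constants depending only on $n$ and $C_0$.
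With Lemma~\ref{lem:round}(i), this gives the first estimate in \eqref{eq:induction}, and it defines $C_1$.
Also, $J_{g_{k+1}}(z)\ge4^nJ_{g_k}(z)$, because the $\rho_i$ are large.

For the second estimate, there are two cases.
If $\|\D g_k(z)\|^n\ge L^{2n}J_{g_k}(z)$, then $|Ae_i|\le C\|A\|/L^2$ for $i\in I(z)$.
By Lemma~\ref{lem:round}(ii), the norm of the differential grows by a factor at most $4$, and so the ratio $\|\D g\|^n/J_g$ does not increase.
Otherwise, the norm grows by a factor at most $2L$, and the new ratio is at most $L^{3n}$.

The third estimate follows from the chain rule:
\[
r_{k+1}\|\D^2g_{k+1}(z)\|\le(L^{5-s}+L)\|A\|\le2L^2\|\D g_{k+1}(z)\| .
\]

Now fix $z\in\R^n$ and $l\ge1$.
Let $k<l$ be the largest index with $z\in S_{5Lr_{k+1}}$; if there is none, then $g_l=\Id$ near $z$.
Near $z$ we have $g_l=g_k\circ\phi_{k+1}$, and $\phi_{k+1}(z)\in S_{r_k}$.
By \eqref{eq:induction}, the maps $g_l$ are therefore quasi-conformal with a constant independent of $l$ and $r_0$.
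They equal the identity outside $S_{r_0}$, so a subsequence converges to a quasi-conformal homeomorphism $g$.
If $z\notin S$, then the sequence is eventually constant near $z$, and the corresponding index satisfies $r_k\asymp\dist(z,S)$.
Thus $J_g(z)\asymp\lambda(B_z)^n$.

Finally, $S$ is a null set.
By compactness, $g\to\Id$ uniformly as $r_0\to0$.
\end{proof}

\subsection{Balancing source and target}

\begin{theorem}\label{thm:balance}
Let $F$ be a quasi-conformal homeomorphism of $\R^n$, and let $S$ be a non-empty compact porous set.
There are quasi-conformal homeomorphisms $g_1,g_2$ of $\R^n$, arbitrarily uniformly close to the identity, such that
\[
\frac{J_{g_2\circ F}(z)}{J_{g_1}(z)}\asymp J_F(z)\frac{|B_z|}{|F(B_z)|}\qquad\text{for almost every }z .
\]
\end{theorem}

\begin{proof}
Constants may depend on $F$ and $S$.
For the theory of weights, see \cite[Chapter~V]{St}.

\emph{Step 1: a common measure.}
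Write $J:=J_F$.
By (Q2), $J\in A_{p'}$ for some $p>1$, that is, $J^{1-p}\in A_p$.
Consider
\[
\mathcal Tw(x):=\sup_{B\ni x}\frac{\int_B|w|}{|B|}+J(x)\sup_{B\ni x}\frac{\int_B|w|}{\int_BJ}.
\]
This sublinear operator is bounded on $L^p(J^{1-p}dx)$.
For the first term, this is Muckenhoupt's theorem.
For the second, it is the maximal theorem for the doubling measure $J\,dx$, applied to $w/J$.
As in \cite{CJR}, the function $w:=\sum_{k\ge0}(2\|\mathcal T\|)^{-k}\mathcal T^k1_{B(0,1)}$ satisfies $\mathcal Tw\le Cw$.
So $w$ is an $A_1$ weight, and the measure $\nu:=w\,dx$ satisfies
\begin{equation}\label{eq:A1}
\frac{\nu(B)}{|F_0(B)|}\le C\frac{\nu(B')}{|F_0(B')|}
\qquad\text{for balls }B'\subset B\text{ and }F_0\in\{\Id,F\}.
\end{equation}

From now on, $B,B'\in\mathcal B(S)$ have radii $R,r$, and $B'$ lies in a fixed multiple of $B$.
By doubling, this multiple affects constants but not exponents.
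A porous set has Assouad dimension less than $n$ \cite{Lu}, and $w\in A_\infty$.
So $\nu(S_r\cap B)\le C(r/R)^\beta\nu(B)$ for some $\beta\in(0,1)$.
Set $\gamma:=\beta/(2n)$ and
\[
\Delta(B):=\nu(B)^{1/n}R^{-\gamma}.
\]
Then $\Delta(B')\le C(r/R)^\gamma\Delta(B)$.
If the balls $B_i\in\mathcal B(S)$ are disjoint, lie in a fixed multiple of $B$, and have radii at most $\sigma R$, then summing over dyadic ranges of radii gives
\begin{equation}\label{eq:packing}
\sum_i\Delta(B_i)^n\le C\sigma^{\beta/2}\Delta(B)^n .
\end{equation}

\emph{Step 2: finitely many slow expansions.}
Fix $F_0\in\{\Id,F\}$, and set $\lambda(B):=\Delta(B)/\diam F_0(B)$.
By (Q1), there is $b\ge1$ with $\diam F_0(B')\ge c(r/R)^b\diam F_0(B)$.
Together with \eqref{eq:A1}, this gives
\begin{equation}\label{eq:lambda}
c(R/r)^\gamma\le\lambda(B')/\lambda(B)\le C(R/r)^b .
\end{equation}
Set $\epsilon:=\beta/(2b)$, and choose an integer $N$ with $b/(\gamma N)\le\kappa(n,\epsilon)$.
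We claim that, for each $t\in\{0,1/N,\dots,1\}$, there is a quasi-conformal $g$, arbitrarily close to the identity, such that $G:=g\circ F_0$ satisfies
\begin{equation}\label{eq:t}
J_G(z)\asymp J_{F_0}(z)\lambda(B_z)^{nt}\qquad\text{for almost every }z .
\end{equation}

For $t=0$, take $g=\Id$.
Suppose that the claim holds for some $t<1$.
By porosity, each $B\in\mathcal B(S)$ contains a ball whose radius and distance from $S$ are comparable to $R$.
Integrating \eqref{eq:t} over that ball and using (Q1), we get $\diam G(B)\asymp\lambda(B)^t\diam F_0(B)$.
So, by \eqref{eq:lambda},
\begin{equation}\label{eq:scales}
c\Big(\frac rR\Big)^b\le\frac{\diam G(B')}{\diam G(B)}\le C\frac{\Delta(B')}{\Delta(B)}\le C\Big(\frac rR\Big)^\gamma .
\end{equation}

To $\hat B\in\mathcal B(G(S))$, with center $G(x)$ and radius $\hat R$, associate the largest $B\in\mathcal B(S)$ centered at $x$ with $G(B)\subset\hat B$.
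Then $\diam G(B)\asymp\hat R$.
Set $\hat\lambda(\hat B):=\lambda(B)^{1/N}$.
By \eqref{eq:lambda} and \eqref{eq:scales}, $\hat\lambda$ satisfies the second condition in \eqref{eq:slow}, with exponents $\gamma/(bN)$ and $b/(\gamma N)$.

For the first condition, consider disjoint balls of radius $\hat r\le\hat R$ centered in $G(S)\cap2\hat B$.
The associated balls $B_i$ are disjoint.
By \eqref{eq:scales}, they have radii at most $C(\hat r/\hat R)^{1/b}R$, and $\Delta(B_i)\ge c(\hat r/\hat R)\Delta(B)$.
By \eqref{eq:packing}, there are at most $C(\hat R/\hat r)^{n-\epsilon}$ of them.
This is the first condition in \eqref{eq:slow} for $G(S)$.

The constants in these estimates depend on $G$, but the exponents do not.
So Proposition~\ref{prop:slow} applies to $G(S)$ and $\hat\lambda$.
It gives $\hat g$ close to the identity, and, by quasisymmetry of $G$, we have $J_{\hat g}(G(z))\asymp\lambda(B_z)^{n/N}$.
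Thus $\hat g\circ g$ proves the claim for $t+1/N$.

Let $g_1$ and $g_2$ be the maps obtained at $t=1$ for $F_0=\Id$ and $F_0=F$.
Then
\[
J_{g_1}(z)\asymp\frac{\Delta(B_z)^n}{|B_z|},\qquad
J_{g_2\circ F}(z)\asymp J_F(z)\frac{\Delta(B_z)^n}{|F(B_z)|}.\qedhere
\]
\end{proof}

\section{QC implies LIP}

\subsection{Local approximation}

\begin{theorem}\label{thm:local}
Let $n\ge2$, and let $f$ be a quasi-conformal embedding of a neighborhood of $\bar B(0,1)\subset\R^n$ into $\R^n$.
Then $f|_{\bar B(0,1)}$ is a uniform limit of bi-Lipschitz embeddings.
\end{theorem}

\begin{proof}
For $n\ne4$, this holds for all topological embeddings, by \cite{Su} and \cite[\S4]{TV}.
Let $n=4$.
By (Q6), we may assume that $f$ is a quasi-conformal homeomorphism of $\R^4$.
Take $F$ and $S$ from Theorem~\ref{thm:holes}, and then $g_1,g_2$ from Theorem~\ref{thm:balance}.
The map $h:=g_2\circ F\circ g_1^{-1}$ is quasi-conformal, and it is as close to $f$ on $\bar B(0,1)$ as we wish.

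Almost every $z\in B(0,3/2)$ lies in one of the holes, and the boundary of that hole is contained in $S$.
So $J_F\asymp J_F(z)$ on $B(z,\dist(z,S))$.
By doubling, $|F(B_z)|\asymp J_F(z)|B_z|$.
Theorem~\ref{thm:balance} now gives $J_h\asymp1$ almost everywhere on $g_1(B(0,3/2))$, which we may assume contains $B(0,5/4)$.
By (Q1), $h$ is bi-Lipschitz on $\bar B(0,1)$.
\end{proof}

\subsection{Manifolds with bounded geometry}

\begin{definition}\label{def:bg}
A connected $n$-manifold $M$ with a complete length metric has \emph{bounded geometry} if there are uniformly bi-Lipschitz embeddings $\varphi_x:B(0,1)\to M$ with $\varphi_x(0)=x$, for $x\in M$.
A homeomorphism between such manifolds is \emph{quasi-conformal} if, up to reflections, its expressions in these charts are $K$-quasi-conformal for one $K$.
\end{definition}

Examples are closed Riemannian manifolds, Riemannian Lie groups, and proper subdomains of $\R^n$ with the quasi-hyperbolic metric.

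\begin{theorem}\label{thm:uniform}
Let $f:M\to M'$ be a quasi-conformal homeomorphism between $n$-manifolds with bounded geometry, $n\ge2$.
If $f$ and $f^{-1}$ are uniformly continuous, then $f$ is a uniform limit of bi-Lipschitz homeomorphisms.
\end{theorem}

\begin{proof}
Fix a small $r>0$, and write $B_i(s):=\varphi_{x_i}(B(0,sr))$.
We choose $r$ and a separated net $\{x_i\}$ so that the sets $B_i(1)$ cover $M$, each $f(B_i(4))$ lies in $\varphi_{f(x_i)}(B(0,1/2))$, and the indices are divided into $q$ colors with the sets $B_i(4)$ of each color disjoint.

The expressions of $f$ in these charts form a precompact family.
Given $\epsilon>0$, apply Theorem~\ref{thm:local} to a sufficiently dense finite subfamily.
We get uniformly bi-Lipschitz embeddings $h_i:B_i(3)\to M'$ within $\epsilon$ of $f$.

Let $s_k:=2-k/q$, and let $W_k$ be the union of the sets $B_i(s_k)$ of color at most $k$.
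We construct embeddings $H_k:W_k\to M'$ with two properties.
First, their pointwise upper and lower Lipschitz constants are bounded above and away from zero, with bounds depending on $\epsilon$.
Second, $\sup d(H_k,f)\to0$ as $\epsilon\to0$.
For $k=1$, use the maps $h_i$.

Given $H_{k-1}$, let $W'$ be the union of the sets $B_j(s_k)$ of color less than $k$.
Let $i$ have color $k$, and work in the chart $\varphi_{x_i}$.
By degree theory and the uniform continuity of $f^{-1}$, the map $g:=h_i^{-1}\circ H_{k-1}$ is defined on $V:=W_{k-1}\cap B_i(5/2)$ for small $\epsilon$, and it tends uniformly to the identity as $\epsilon\to0$.
Apply Lemma~\ref{lem:cut}, with $E$ the closure of $B_i(s_k)$.
We choose $t$, independently of $i$ and $\epsilon$, so small that $V'\supset W'\cap B_i(9/4)$ and $E_t\subset B_i(2)$.
Define $H_k:=h_i$ on $B_i(s_k)$, $H_k:=h_i\circ\tilde g$ on $W'\cap B_i(9/4)$, and $H_k:=H_{k-1}$ on the rest of $W'$.

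These definitions agree on overlaps.
The pointwise bounds follow from Lemma~\ref{lem:cut}(ii) off $E$, and from Lemma~\ref{lem:cut}(i) on $E$.
The latter also shows that $H_k$ is close to $f$.
So two points with the same image are close to each other.
Hence they lie in a common $B_i(9/4)$ of color $k$, or both lie outside all the $B_i(2)$ of color $k$.
In either case they coincide.

The map $H_q:M\to M'$ is injective, open, and proper, and so it is a homeomorphism.
It is bi-Lipschitz because $M$ and $M'$ are length spaces.
\end{proof}

By (Q4), we obtain the following.

\begin{corollary}\label{cor:qh}
With respect to the quasi-hyperbolic metrics, every quasi-conformal homeomorphism between proper subdomains of $\R^n$, $n\ge2$, is a uniform limit of bi-Lipschitz homeomorphisms.
\end{corollary}

\subsection{Lipschitz structures on $4$-manifolds}

\begin{theorem}\label{thm:structures}
\leavevmode
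\begin{enumerate}
\item Let $f:M\to M'$ be a locally quasi-conformal homeomorphism between Lipschitz $4$-manifolds.
Let $d$ be a metric inducing the topology of $M'$, and let $\epsilon:M\to(0,\infty)$ be continuous.
Then there is a locally bi-Lipschitz homeomorphism $h:M\to M'$ with $d(h,f)<\epsilon$.
\item Every quasi-conformal $4$-manifold has a Lipschitz atlas compatible with its quasi-conformal structure.
Any two such atlases are related by locally bi-Lipschitz homeomorphisms arbitrarily close to the identity.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $U$ be a relatively compact ball in a chart, with $f(\bar U)$ contained in a chart.
Replace $f|_U$ by a map from Corollary~\ref{cor:qh}.
This changes neither the image of $U$ nor the boundary values.
By (Q3), the result is a locally quasi-conformal homeomorphism.
It is as close to $f$ as we wish, and it is locally bi-Lipschitz on $U$.

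The new map also remains bi-Lipschitz near each point of $\partial U$ near which $f$ was bi-Lipschitz.
Indeed, near such a point $\dist(f(x),\partial f(U))\asymp\dist(x,\partial U)$, and so the new differential and its inverse are bounded there.

To prove (1), perform this operation successively on the members of a locally finite cover by such balls.
Choose the errors so small that the closure of each ball is still mapped into its target chart, and that their sum at each point is less than $\epsilon$.
This is possible because each closed ball meets only finitely many others.

Uniqueness in (2) is (1) for the identity map.
For existence, take a locally finite family of compact sets $C_j$ whose interiors cover $M$, with each $C_j$ in the domain of a quasi-conformal chart $\varphi_j$.
Suppose that a compatible Lipschitz atlas is given near $C:=C_1\cup\dots\cup C_{j-1}$.
Apply the operation to $\varphi_j$ in finitely many small balls of this atlas that cover $C\cap C_j$.
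The new chart is quasi-conformal, and it is locally bi-Lipschitz on an open set $X\supset C\cap C_j$.
Since $C\setminus X$ and $C_j\setminus X$ are disjoint compact sets, $C$ and $C_j$ have neighborhoods whose intersection lies in $X$.
Restricting the atlas and the new chart to these neighborhoods, we get a compatible Lipschitz atlas near $C\cup C_j$.
It agrees with the previous one near $C$, so the induction defines an atlas on $M$.
\end{proof}

\subsection{Riemannian Lie groups}
We use two results of \cite[Theorems~1.2 and~1.4]{FLNOP}, in the Riemannian case: a quasi-conformal map between non-compact geodesic Lie groups of dimension at least $2$ is globally quasisymmetric, and the two groups have the same growth dimension.

\begin{theorem}\label{thm:Lie}
Let $f:G_1\to G_2$ be a quasi-conformal homeomorphism between connected Lie groups of dimension $n\ge2$ with left-invariant Riemannian metrics.
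Then $f$ is a uniform limit of bi-Lipschitz homeomorphisms, or both groups are bi-Lipschitz equivalent to $\R^n$.
In particular, $G_1$ and $G_2$ are bi-Lipschitz equivalent.
\end{theorem}

\begin{proof}
For compact groups, Theorem~\ref{thm:uniform} applies directly.
Otherwise, $f$ is quasisymmetric.
Consider the functions $\diam f(B(x,1))$ on $G_1$ and $\diam f^{-1}(B(y,1))$ on $G_2$.
If both are bounded, then $f$ and $f^{-1}$ are uniformly continuous by quasisymmetry, and Theorem~\ref{thm:uniform} applies.

If one of them is unbounded, then by quasisymmetry the other has infimum $0$.
So we may assume that $\ell_k:=\diam f(B(x_k,1))\to0$ for some sequence $x_k$.
The maps
\[
x\mapsto\ell_k^{-1}\log\big(f(x_k)^{-1}f(x_kx)\big)
\]
are defined and uniformly quasisymmetric on balls that exhaust $G_1$.
A subsequence converges to a quasisymmetric embedding $G_1\to\R^n$.
It is proper and open, hence onto.
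Therefore both groups are quasi-conformally equivalent to $\R^n$.
So they are contractible and have polynomial growth of degree $n$.

A connected Lie group of polynomial growth has compact Levi factor, so each $G_j$ is solvable and simply connected.
For suitable left-invariant Riemannian metrics, such a group is isometric to its nilshadow, which is a simply connected nilpotent group of the same dimension; see \cite{Br}.
By the Bass--Guivarc'h formula, a nilshadow of dimension $n$ and growth degree $n$ is abelian.
Hence each $G_j$ is bi-Lipschitz equivalent to $\R^n$.
\end{proof}

\end{document}
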